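# Low-Error Two-Source Extractors from the Hardness of Inner Product

Claude

*Autonomous unpublished manuscript*

## Abstract

Explicit two-source extractors are known for entropy $O(\log n)$, but their error is at least $1/\mathrm{poly}(n)$. The best published construction with negligible error needs entropy $n^{1-\Omega(1)}$. We reduce the low-error problem to one question in communication complexity, namely the cost $\mathsf R(L)$ of the $L$-bit inner product function for randomized PP protocols.

Specifically, we give a polynomial time function that is a two-source extractor for entropy $k$, with error $\varepsilon$ and output length $0.9k$, whenever $\mathsf R(k/3)\ge \log^C(n/\varepsilon)$. We also give a version that is non-malleable against many tamperings. This has two consequences.

1. By the recent result that $\mathsf R(L)$ is not polylogarithmic, for every $\delta>0$ and infinitely many $n$ we obtain two-source extractors and non-malleable two-source extractors with negligible error for entropy $2^{(\log n)^\delta}$.
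2. Any bound $\mathsf R(L)\ge L^{\Omega(1)}$ gives both objects for all $n$ and all $k\ge \mathrm{polylog}(n)$, with error $2^{-k^{\Omega(1)}}$.

The reduction is unconditional. The polynomial bound in the second item is a hypothesis in this paper.

## 1 Introduction

A randomness extractor turns imperfect randomness into nearly uniform bits. The quality of its input is measured by min-entropy.

**Definition 1.1.** A random variable $X$ on $\{0,1\}^n$ is an *$(n,k)$-source* if $\Pr[X=x]\le 2^{-k}$ for all $x$. We also say that $X$ has entropy at least $k$.

No deterministic function extracts from a single such source. The most basic setting where deterministic extraction is possible has two independent sources.

### 1.1 Two-source extractors

**Definition 1.2.** A function $\mathsf{TExt}:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m$ is a *$(k,\varepsilon)$ two-source extractor* if $\mathsf{TExt}(X,Y)\approx_\varepsilon U_m$ for all independent $(n,k)$-sources $X,Y$. It is *strong in $Y$* if $(\mathsf{TExt}(X,Y),Y)\approx_\varepsilon (U_m,Y)$, and similarly for $X$.

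A random function works for $k=O(\log(n/\varepsilon))$. Chor and Goldreich [CG88] gave an explicit construction for $k>n/2$, and Bourgain [Bou05] went slightly below this rate. Chattopadhyay and Zuckerman [CZ19] reached $k=\mathrm{polylog}(n)$ by using non-malleable extractors and resilient functions. Better non-malleable extractors, combined with the reduction in [BDT17], lowered the entropy to $O(\log n\log\log n/\log\log\log n)$ [Li19] and then to $O(\log n)$ [Li23].

The last two results have constant error, and [CZ19] has error $n^{-\Omega(1)}$. Cryptographic applications need error $n^{-\omega(1)}$. The obstacle is the final resilient function. It has $\mathrm{poly}(n)$ inputs, and by [KKL88] a single bad input can bias it by $1/\mathrm{poly}(n)$. A conditional way around this, based on non-malleable extractors with very short seeds, appears in [BCDLT18]. Low-error two-source *condensers* for polylogarithmic entropy were given in [BCDT19].

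Low-error extractors have improved very recently. Li [Li26] and Lewko [Lew26] handle every constant entropy rate. Doron and Goodman [DG26] handle entropy $n^{1-c}$ for a small constant $c>0$, with error $2^{-n^{\Omega(1)}}$.

### 1.2 Non-malleable two-source extractors

The following notion is due to Cheraghchi and Guruswami [CG14] for $t=1$, and to Chattopadhyay, Goyal and Li [CGL16] in general.

**Definition 1.3.** A function $\mathsf{nmExt}:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m$ is a *$t$-non-malleable $(k,\varepsilon)$ two-source extractor* if the following holds. Let $X,Y$ be independent $(n,k)$-sources. For $i\in[t]$ let $f_i,g_i:\{0,1\}^n\to\{0,1\}^n$, where at least one of $f_i,g_i$ has no fixed points. Put $W_0=\mathsf{nmExt}(X,Y)$ and $W_i=\mathsf{nmExt}(f_i(X),g_i(Y))$. Then
$$(W_0,W_1,\dots,W_t)\approx_\varepsilon(U_m,W_1,\dots,W_t).$$
It is *strong in $Y$* if this remains true with $Y$ appended to both sides.

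The same gap appears here. Polylogarithmic entropy is known with polynomially small error [LZ24], while the low-error construction in [Li26] needs entropy $\Omega(n/\log n)$.

### 1.3 Randomized PP protocols

A *rectangle* in $\mathcal X\times\mathcal Y$ is a set $P\times Q$. The *weight* $\|g\|$ of a function $g:\mathcal X\times\mathcal Y\to\mathbb Z$ is the least $\sum_j|c_j|$ over all ways of writing $g=\sum_j c_j\mathbf 1_{P_j\times Q_j}$ with integers $c_j$. Weight is subadditive. It is also submultiplicative, since an intersection of rectangles is a rectangle.

**Definition 1.4.** Let $\mathsf R(L)$ be the least $c\ge0$ for which there is a distribution over functions $g:\{0,1\}^L\times\{0,1\}^L\to\mathbb Z$ of weight at most $2^c$ such that, for all $u,v$,
$$\Pr_g\big[g(u,v)(-1)^{\langle u,v\rangle}>0\big]\ge 2/3 .$$

The function $\mathsf R$ is non-decreasing, and $\mathsf R(L)\le L+1$.

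A function $g$ of weight $2^c$ gives a PP protocol [BFS86] of cost $O(c+1)$ for the sign of $2g-1$. The players sample one signed rectangle from the expansion of $2g-1$. They output its sign if their input lies in it, and a random sign otherwise. Hence a lower bound for inner product against randomized PP protocols, the model behind the class $\mathsf{BP}\cdot\mathsf{PP}^{cc}$, is also a lower bound on $\mathsf R$. This class contains the communication polynomial hierarchy [Tar93, Wun12], and explicit lower bounds against it were open for decades.

The recent preprint [IP26] shows that inner product is hard for this model. We use that result only in the following qualitative form.

**Theorem 1.5** ([IP26]). Inner product is not in $\mathsf{BP}\cdot\mathsf{PP}^{cc}$. Consequently, for every $a$ there are infinitely many $L$ with $\mathsf R(L)\ge(\log L)^a$.

### 1.4 Our Results

Throughout, *explicit* means computed in time $\mathrm{poly}(n)$ by one deterministic algorithm that receives the parameters as input. The polynomial does not depend on $\varepsilon$. Our two main theorems use neither Theorem 1.5 nor any unproved statement.

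**Theorem 1.6.** There is a constant $C$ such that the following holds for all $3\le k\le n$ and $0<\varepsilon\le1/2$. If
$$\mathsf R(\lfloor k/3\rfloor)\ge(\log(n/\varepsilon))^C,$$
then there is an explicit $(k,\varepsilon)$ two-source extractor with output length $\lfloor0.9k\rfloor$.

**Theorem 1.7.** There is a constant $C$ such that the following holds for all $n\ge2$, all $t,m,L\ge1$ and $0<\varepsilon\le1/2$. If
$$\mathsf R(L)\ge(tm\log(n/\varepsilon))^C\qquad\text{and}\qquad L^C\le k\le n,$$
then there is an explicit $t$-non-malleable $(k,\varepsilon)$ two-source extractor with output length $m$, which is strong in $Y$.

Together with Theorem 1.5, these give negligible error far below polynomial entropy.

**Theorem 1.8.** Fix $0<\delta<1$ and $b\ge1$. Let $k=\lceil2^{(\log n)^\delta}\rceil$ and $\varepsilon=2^{-(\log n)^b}$. There are two polynomial time computable families of functions such that, for infinitely many $n$:

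- the first is a $(k,\varepsilon)$ two-source extractor with output length $\lfloor0.9k\rfloor$;
- the second is a $t$-non-malleable $(k,\varepsilon)$ two-source extractor with $t=m=\lceil(\log n)^b\rceil$.

A polynomial lower bound, with any exponent, gives polylogarithmic entropy at all lengths.

**Theorem 1.9.** Suppose that $\mathsf R(L)\ge L^\beta$ for some constant $\beta>0$ and all large $L$. Then there is a constant $C'$ such that the following holds for all large $n$ and all $k\le n$.

1. If $k\ge(\log n)^{C'}$, there is an explicit two-source extractor for entropy $k$ with error $2^{-k^{1/C'}}$ and output length $\lfloor0.9k\rfloor$.
2. If $0<\varepsilon\le 1/2$ and $k\ge(tm\log(n/\varepsilon))^{C'}$, there is an explicit $t$-non-malleable $(k,\varepsilon)$ two-source extractor with output length $m$.

**Remark 1.10.** We prove no lower bound on $\mathsf R$ ourselves. We rely on the announced result of [IP26], and have not examined its proof or the rate it obtains. For this reason Theorem 1.8 uses only the weakest form of that result, and the polynomial rate in Theorem 1.9 is stated as a hypothesis. If the bound in [IP26] is polynomial, then Theorem 1.9 is unconditional.

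### 1.5 Overview of The Constructions and Techniques

The extractor computes a short seed from the two sources, and applies that seed to the same two sources:
$$S=\mathsf{Seed}(X,Y),\qquad W=\mathsf{IP}\big(\mathsf{Ext}(X,S),\mathsf{Ext}(Y,S)\big).$$
Here $S$ has $d=O(\log(n/\varepsilon))$ bits, $\mathsf{Ext}$ is a strong seeded extractor with $L\gg d$ output bits, and $\mathsf{IP}$ is the inner product extractor.

**The seed.** We do not need $S$ to be close to uniform, only to have high entropy. Hence the barrier of [KKL88] does not apply. The function $\mathsf{Seed}$ is essentially the condenser of Ben-Aroya, Cohen, Doron and Ta-Shma [BCDT19], which applies the resilient function of [CZ19] to $d$ columns of a table.

**The dependence problem.** Reusing a seed obtained from the sources is an idea of Gabizon, Raz and Shaltiel [GRS06, Sha08]. Their analysis starts from an extractor that already has small error, which we do not have. The recycling arguments in [Li19] work differently. They fix a short transcript, after which the sources are still independent. That is not available either, because conditioned on $S=s$ the sources are correlated. For a general condenser, the event $S=s$ could even determine $W$.

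**Using the form of the correlation.** Our main observation is that this particular event is simple. Each entry of the table is computed by a protocol in which one short message passes from $Y$ to $X$, and the resilient function has constant depth. So $S=s$ is decided by a constant depth circuit of size $2^{\mathrm{poly}(d)}$ whose inputs are functions of $X$ alone or of $Y$ alone. If inner product has correlation much less than $2^{-d}$ with all such circuits, then we can sum over $s$. We never need to restore independence.

A lower bound on $\mathsf R$ concerns constant error, whereas we need exponentially small correlation. Two standard tools close this gap. Random self-reduction turns a circuit with correlation $\eta$ into a vote of $O(\eta^{-2})$ circuits. Probabilistic polynomials then turn this vote into a function of small weight. Since $\mathsf R$ measures the logarithm of the weight, the cost is only polylogarithmic in $1/\eta$.

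**Non-malleability.** The tampered seeds are decided by circuits of the same kind, so we can sum over them too. Following [CGL16], we generate an advice string and apply a correlation breaker. We use it to make one *argument* of the final inner product independent of its tampered versions. After those versions are fixed, the tampered outputs depend only on $Y$, and the correlation bound applies again.

**Organization.** Section 2 gives preliminaries. Section 3 proves the correlation bound, and Section 4 analyzes the seed generator. Sections 5 and 6 construct the two extractors. Section 7 lists open problems.

## 2 Preliminaries

Logarithms are base 2. We write $U_m$ for a uniform $m$-bit string that is independent of the other variables displayed with it. For $w,z\in\{0,1\}^m$ let $\chi_w(z)=(-1)^{\langle w,z\rangle}$.

### 2.1 Probability Distributions

We write $\Delta$ for statistical distance, and $A\approx_\varepsilon B$ if $\Delta(A,B)\le\varepsilon$.

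**Lemma 2.1.** Let $W$ take values in $\{0,1\}^L$, and suppose $(W,V)\approx_\delta(U_L,V)$. Then with probability at least $1-2\delta$ over $(w,v)\sim(W,V)$, we have $\Pr[W=w\mid V=v]\le2^{1-L}$.

*Proof.* Let $p$ be the probability of the set of pairs that violate the bound. This set has probability at most $p/2$ under $(U_L,V)$. Hence $p/2\le\delta$. ∎

**Lemma 2.2** (XOR lemma). Let $W$ take values in $\{0,1\}^m$. Suppose $|\mathbb E[\chi_w(W)\theta(V)]|\le\delta$ for every $w\ne0$ and every function $\theta$ with values in $[-1,1]$. Then $(W,V)\approx_{2^m\delta}(U_m,V)$.

*Proof.* By Fourier inversion, for each $v$ the distance of $(W\mid V=v)$ from uniform is at most $\sum_{w\ne0}|\mathbb E[\chi_w(W)\mid V=v]|$. Average over $v$. For each $w$, take $\theta(v)$ to be the sign of the conditional expectation. ∎

**Lemma 2.3** ([MW97]). Let $X$ have entropy at least $k$, and let $V$ take at most $2^\ell$ values. With probability at least $1-\eta$ over $v\sim V$, the source $(X\mid V=v)$ has entropy at least $k-\ell-\log(1/\eta)$.

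### 2.2 Prerequisites from Previous Work

A function $\mathsf{Ext}:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^m$ is a *strong $(k,\delta)$-extractor* if $(\mathsf{Ext}(X,S),S)\approx_\delta(U_m,S)$ for every $(n,k)$-source $X$ and an independent uniform seed $S$. The seed can always be lengthened by adding bits that are ignored.

**Theorem 2.4** ([GUV09]). There is a constant $c_0\ge1$ such that, for $0<\delta\le1/2$ and $1.01m+c_0\log(n/\delta)\le k\le n$, there is an explicit strong $(k,\delta)$-extractor with output length $m$ and seed length at most $c_0\log(n/\delta)$.

We fix the constant
$$\gamma=\frac1{4c_0}$$
for the rest of the paper. Taking $\delta=2^{-2\gamma d}$ gives the following.

**Corollary 2.5.** If $d\ge2c_0\log n$ and $2m+d\le n$, there is an explicit strong $(2m+d,\,2^{-2\gamma d})$-extractor with seed length $d$ and output length $m$.

We use the multi-bit inner product function [CG88, DEOR04]. For $m\le L$, identify $\{0,1\}^L$ with $\mathbb F_{2^L}$ and let $\mathsf{IP}(u,v)$ be the first $m$ bits of the product $uv$. For $w\ne0$ the bilinear form $\langle w,\mathsf{IP}(u,v)\rangle$ is non-degenerate. So there is an invertible matrix $M_w$ over $\mathbb F_2$ with
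$$\chi_w(\mathsf{IP}(u,v))=(-1)^{\langle u,M_wv\rangle}.\tag{1}$$

**Definition 2.6.** A function $\mathsf{AdvCB}:\{0,1\}^n\times\{0,1\}^\ell\times\{0,1\}^a\to\{0,1\}^m$ is a *$(t,k,\eta)$-correlation breaker with advice* if the following holds. Let $(X_0,\dots,X_t)$ be independent of $(\sigma_0,\dots,\sigma_t)$, where $X_0$ is an $(n,k)$-source and $\sigma_0$ is uniform. Let $\alpha_0,\dots,\alpha_t$ be fixed strings with $\alpha_0\notin\{\alpha_1,\dots,\alpha_t\}$. Then the outputs $A_i=\mathsf{AdvCB}(X_i,\sigma_i,\alpha_i)$ satisfy
$$(A_0,A_1,\dots,A_t,\sigma_0,\dots,\sigma_t)\approx_\eta(U_m,A_1,\dots,A_t,\sigma_0,\dots,\sigma_t).$$

Polynomial parameters are enough for us.

**Theorem 2.7** ([CGL16]; see also [Coh16, CL16]). For a sufficiently large constant $c$ the following holds. Let $t,a,m\ge1$ and $0<\eta\le1/2$, and suppose $\ell=\lceil(tam\log(n/\eta))^c\rceil\le n$. Then there is an explicit $(t,\ell,\eta)$-correlation breaker with advice that has seed length $\ell$, advice length $a$ and output length $m$.

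For $f:\{0,1\}^D\to\{0,1\}$ and $Q\subseteq[D]$, let $I_Q(f)$ be the probability that $f$ is non-constant after the bits outside $Q$ are fixed uniformly at random.

**Theorem 2.8** ([CZ19]). For every constant $\delta>0$ and all large $D$, there is a polynomial time computable monotone function $\mathsf{Res}:\{0,1\}^D\to\{0,1\}$ such that:

- $\mathsf{Res}$ has a circuit of depth 4 and size $D^{O(1)}$;
- $|\mathbb E[\mathsf{Res}(U_D)]-1/2|\le D^{-\Omega(1)}$;
- $I_Q(\mathsf{Res})\le|Q|/D^{1-\delta}$ for every $Q\subseteq[D]$.

**Theorem 2.9** ([Bra10]). A circuit of depth $h$ and size $s$ is $\delta$-fooled by every $r$-wise independent distribution, for some $r=(\log(s/\delta))^{O(h^2)}$.

**Theorem 2.10** ([AGM03]). Suppose that every set of at most $r$ coordinates of a distribution on $\{0,1\}^M$ is $\delta$-close to uniform. Then the distribution is $2M^r\delta$-close to an $r$-wise independent distribution.

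## 3 Inner Product and Rectangle Circuits

**Definition 3.1.** A *rectangle circuit* on $\mathcal X\times\mathcal Y$ is a circuit with NOT gates and unbounded fan-in AND and OR gates. Each input node is an arbitrary Boolean function of $x$ alone or of $y$ alone. The *size* is the number of nodes. The *depth* is the largest number of AND and OR gates on a path.

Substituting a function of $x$ for $x$, and a function of $y$ for $y$, changes neither the size nor the depth.

The next lemma is the standard probabilistic polynomial of [BRS91, Tar93]. We include the proof in order to track the weight.

**Lemma 3.2.** Let $F$ be a rectangle circuit of size at most $s\ge2$ and depth at most 10, and let $0<\delta\le1/2$. There is a distribution over integer valued functions $g$ of weight at most $2^{(\log(s/\delta))^{O(1)}}$ such that $\Pr_g[g(x,y)\ne F(x,y)]\le\delta$ for every $(x,y)$.

*Proof.* An input node has weight at most 1. Remove double negations, replace a NOT gate by $1-z$, and express each AND gate through OR and NOT.

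Consider an OR gate with inputs $z_1,\dots,z_p$, where $p\le s$. For each $j\in\{1,\dots,\lceil\log s\rceil+1\}$, choose $\lceil8\ln(s/\delta)\rceil$ independent sets $T\subseteq[p]$, each of which contains every index independently with probability $2^{-j}$. Replace the gate by
$$1-\prod_T\Big(1-\sum_{i\in T}z_i\Big).$$

If all inputs are 0, this expression is 0. Suppose instead that exactly $e\ge1$ inputs are 1. For $j=\lceil\log e\rceil+1$ we have $1/4<e2^{-j}\le1/2$. A set chosen at this rate contains exactly one of these inputs with probability at least $e2^{-j}(1-e2^{-j})\ge1/8$, and then the expression is 1. So on its true inputs the replacement errs with probability at most $\delta/s$. A union bound over the gates gives the error bound.

The product has $b=O(\log^2(s/\delta))$ factors. If the inputs of a gate have weight at most $K\ge2$, then its output has weight at most $(sK)^{O(b)}$. After ten levels the logarithm of the weight is $O(b^{10}\log s)$. ∎

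**Definition 3.3.** We say that $L$ is *$(s,\eta)$-hard* if every rectangle circuit $F$ on $\{0,1\}^L\times\{0,1\}^L$ of size at most $s$ and depth at most 10 satisfies
$$\Big|\mathbb E_{u,v}\big[F(u,v)(-1)^{\langle u,v\rangle}\big]\Big|\le\eta,$$
where $u,v$ are independent and uniform.

The following lemma is our only use of randomized PP protocols.

**Lemma 3.4.** There is a constant $c_1$ such that, for $s\ge2$ and $0<\eta\le1/2$, if $\mathsf R(L)>(\log(s/\eta))^{c_1}$ then $L$ is $(s,\eta)$-hard.

*Proof.* Suppose that $F$ violates the definition, and let $\xi\in\{\pm1\}$ be the sign of its correlation. For $a,b\in\{0,1\}^L$ define
$$\lambda_{a,b}(u,v)=\xi\,(-1)^{\langle u,b\rangle+\langle a,v\rangle+\langle a,b\rangle}.$$
This is a sign depending on $u$ times a sign depending on $v$, so it has weight at most 4. For every fixed $(u,v)$ and uniform $a,b$, the random variable
$$(-1)^{\langle u,v\rangle}\lambda_{a,b}(u,v)F(u+a,v+b)=\xi\,F(u+a,v+b)(-1)^{\langle u+a,v+b\rangle}$$
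has mean greater than $\eta$ and variance at most 1.

Let $T=\lceil6/\eta^2\rceil$ and choose independent uniform pairs $(a_j,b_j)$ for $j\in[T]$. By Chebyshev's inequality, the sum
$$\sum_{j=1}^T\lambda_{a_j,b_j}(u,v)\,F(u+a_j,v+b_j)$$
is non-zero and has sign $(-1)^{\langle u,v\rangle}$, except with probability $1/(T\eta^2)\le1/6$.

Now replace $F$ by an independent sample $g$ from Lemma 3.2, with $\delta=1/(6T)$. This changes the value of the sum at $(u,v)$ with probability at most $1/6$. The new sum has weight at most $4T\|g\|$. Hence $\mathsf R(L)\le(\log(s/\eta))^{O(1)}$, which contradicts the hypothesis when $c_1$ is large. ∎

In our applications the two arguments of the inner product are functions of the sources, and the circuit sees the entire sources. The next lemma covers this case.

**Lemma 3.5.** Let $L$ be $(s+3,\eta)$-hard. Let $X,Y$ be independent random variables on finite sets $\mathcal X,\mathcal Y$. Suppose we are given the following.

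- A rectangle circuit $F$ on $\mathcal X\times\mathcal Y$ of size at most $s$ and depth at most 9.
- Maps $A:\mathcal X\to\{0,1\}^L$ and $B:\mathcal Y\to\{0,1\}^L$.
- A function $\phi:\mathcal X\to[-1,1]$ with $\phi(x)=0$ whenever $\Pr[A(X)=A(x)]>2^{1-L}$.
- A function $\psi:\mathcal Y\to[-1,1]$ with $\psi(y)=0$ whenever $\Pr[B(Y)=B(y)]>2^{1-L}$.

Then for every $w\ne0$,
$$\Big|\mathbb E\big[\phi(X)\psi(Y)F(X,Y)\,\chi_w(\mathsf{IP}(A(X),B(Y)))\big]\Big|\le16\eta .$$

*Proof.* By (1), after replacing $B$ with $M_wB$ we may assume that the last factor is $(-1)^{\langle A(X),B(Y)\rangle}$. Split $\phi$ and $\psi$ into positive and negative parts. It then suffices to prove the bound $4\eta$ when $\phi,\psi\ge0$.

For each $u\in\{0,1\}^L$, independently choose $x(u)\in A^{-1}(u)\cup\{\bot\}$ with
$$\Pr[x(u)=x]=2^{L-1}\phi(x)\Pr[X=x]\qquad(x\in A^{-1}(u)).$$
These probabilities sum to at most 1, by the condition on $\phi$. Choose $y(v)$ in the same way, independently.

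Let $F'(u,v)=0$ if $x(u)=\bot$ or $y(v)=\bot$, and let $F'(u,v)=F(x(u),y(v))$ otherwise. For every outcome of the choices, $F'$ is a rectangle circuit of size at most $s+3$ and depth at most 10. Its correlation with $(-1)^{\langle u,v\rangle}$ is therefore at most $\eta$ in absolute value. The average of this correlation over the choices equals
$$\frac14\,\mathbb E\big[\phi(X)\psi(Y)F(X,Y)(-1)^{\langle A(X),B(Y)\rangle}\big],$$
and the lemma follows. ∎

## 4 A Seed Generator of Constant Depth

The construction in this section and its entropy analysis follow [CZ19, BCDT19]. We give the details because we need both a bound on the probability of every single output and a description of the generator as a rectangle circuit.

**Construction 4.1.** Let $n$ be sufficiently large and let $d\ge2c_0\log n$.

*Ingredients:*

- Let $D=2^{\lfloor2c_0\log n\rfloor}$, so that $n\le D\le n^{2c_0}$. We identify $[D]$ with the strings of length $\log D$.
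- Let $\mathsf{Res}:\{0,1\}^D\to\{0,1\}$ be the function from Theorem 2.8 with $\delta=1/(4c_0)$.
- Let $r=d^{O(1)}$ be such that $r$-wise independence $2^{-d}$-fools every AND of $d$ possibly negated restrictions of $\mathsf{Res}$. Such an $r$ exists by Theorem 2.9.
- Let $\zeta=2^{-d}/(2r(Dd)^{r+2})$.
- Let $\mathsf{CB}$ be the $(r,\ell_0,\zeta^2)$-correlation breaker from Theorem 2.7, with advice length $\log D$ and output length $d$. Its seed length is $\ell_0=d^{O(1)}$.
- Let $\mathsf{Samp}:\{0,1\}^n\times[D]\to\{0,1\}^{\ell_0}$ be the $(k_1,1/n)$-extractor from Theorem 2.4, with $k_1=2\ell_0+d$.

*On input $(x,y)$:*

1. For each $i\in[D]$, compute the row $Z_i=\mathsf{CB}(x,\mathsf{Samp}(y,i),i)\in\{0,1\}^d$.
2. Output the string $\mathsf{Seed}(x,y)\in\{0,1\}^d$ whose $j$'th bit is $\mathsf{Res}(Z_{1,j},\dots,Z_{D,j})$.

**Lemma 4.2.** There is an integer constant $c_2$ such that the following holds with $k_0=d^{c_2}$. If $k_0\le n$, then $\mathsf{Seed}$ is explicit, and for every $s\in\{0,1\}^d$:

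1. The predicate $\mathsf{Seed}(x,y)=s$ has a rectangle circuit of depth at most 7 and size at most $2^{k_0}$.
2. For all independent $(n,k_0)$-sources $X,Y$, we have $\Pr[\mathsf{Seed}(X,Y)=s]\le2^{-(1-\gamma)d}$.

*Proof.* Choose $c_2$ so that $k_0\ge k_1+d$ and so that the size bound below holds. There are $D=\mathrm{poly}(n)$ rows, so the function is explicit.

For the first item, write
$$Z_{i,j}=\bigvee_{\sigma\in\{0,1\}^{\ell_0}}\Big([\mathsf{Samp}(y,i)=\sigma]\wedge[\mathsf{CB}(x,\sigma,i)_j=1]\Big).$$
This is a rectangle circuit of depth 2 and size $O(2^{\ell_0})$. Applying $\mathsf{Res}$ adds four levels, and comparing with $s$ adds one more. The total size is $d\cdot D^{O(1)}\cdot2^{\ell_0}\le2^{k_0}$.

For the second item, call $\sigma\in\{0,1\}^{\ell_0}$ *bad* if there are $i\in[D]$, indices $i_1,\dots,i_r\ne i$ and seeds $\sigma_1,\dots,\sigma_r$ such that
$$\Delta\Big(\big(\mathsf{CB}(X,\sigma,i),V\big),\big(U_d,V\big)\Big)>\zeta,\qquad\text{where }V=\big(\mathsf{CB}(X,\sigma_h,i_h)\big)_{h\in[r]}.$$

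Fix $i,i_1,\dots,i_r$, and choose $\sigma_1,\dots,\sigma_r$ as functions of $\sigma$ that maximize this distance. By Definition 2.6, the distance has average at most $\zeta^2$ over a uniform $\sigma$. So it exceeds $\zeta$ for at most a $\zeta$ fraction of the seeds. By a union bound over the indices, the bad seeds have density at most $D^{r+1}\zeta\le1/n$.

Let $Q(y)=\{i:\mathsf{Samp}(y,i)\text{ is bad}\}$. Fewer than $2^{k_1}$ strings $y$ have $|Q(y)|>2D/n$, since otherwise the uniform distribution on those strings would violate the guarantee of $\mathsf{Samp}$. Hence $|Q(Y)|\le2D/n$ except with probability $2^{k_1-k_0}\le2^{-d}$.

Fix such a $y$, and put $Q=Q(y)$. Each row outside $Q$ is $\zeta$-close to uniform given any $r$ other rows. By a hybrid argument, any $r$ or fewer rows outside $Q$ are jointly $r\zeta$-close to uniform. By Theorem 2.10, the bits of all the rows outside $Q$ are within distance $2(Dd)^r r\zeta\le2^{-d}$ of an $r$-wise independent distribution.

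Let $E_j$ be the event that $\mathsf{Res}$ outputs $s_j$ on column $j$ after all entries of that column in $Q$ are replaced by $s_j$. Since $\mathsf{Res}$ is monotone, $\mathsf{Seed}(X,y)=s$ implies $E_1\wedge\dots\wedge E_d$. This conjunction depends only on the rows outside $Q$.

If those rows were uniform, the events $E_j$ would be independent. Each would have probability at most $1/2+\rho$, where
$$\rho=D^{-\Omega(1)}+I_Q(\mathsf{Res})\le n^{-\Omega(1)}+2D^{\delta}/n=n^{-\Omega(1)}.$$

We now add three errors of at most $2^{-d}$ each, from Theorem 2.9, from Theorem 2.10 and from the choice of $y$. This gives
$$\Pr[\mathsf{Seed}(X,Y)=s]\le(1/2+\rho)^d+3\cdot2^{-d}\le2^{-d+3\rho d+2}.$$
For large $n$ this is at most $2^{-(1-\gamma)d}$. ∎

Because the bound holds for every output, the seed also avoids small sets that depend on one of the sources.

**Lemma 4.3.** Let $X,Y$ be independent $(n,k_0+2d)$-sources and let $S=\mathsf{Seed}(X,Y)$. For any family of sets $T_x\subseteq\{0,1\}^d$,
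$$\Pr[S\in T_X]\le2^{-d}+2^{\gamma d}\Pr[U_d\in T_X].$$
The same holds for a family of sets indexed by the value of $Y$.

*Proof.* Fix $s$. Fewer than $2^{k_0}$ strings $x$ satisfy $\Pr[\mathsf{Seed}(x,Y)=s]>2^{-(1-\gamma)d}$. Otherwise the uniform distribution on them, together with $Y$, would contradict Lemma 4.2.

Taking the union over $s$ gives a set of at most $2^{k_0+d}$ strings, which contains $X$ with probability at most $2^{-d}$. Every other $x$ satisfies $\Pr[\mathsf{Seed}(x,Y)\in T_x]\le2^{\gamma d}|T_x|/2^d$. Averaging over $x$ proves the bound. Lemma 4.2 treats the two sources symmetrically, so the same proof applies to $Y$. ∎

Let $\mathsf{Ext}$ be an extractor from Corollary 2.5 with output length $p$. Given a source $X$, call $x$ *light for $s$* if
$$\Pr[\mathsf{Ext}(X,s)=\mathsf{Ext}(x,s)]\le2^{1-p}.$$
Define light values of $Y$ in the same way.

**Corollary 4.4.** Let $X,Y$ be independent sources with entropy at least $\max\{k_0+2d,\,2p+d\}$, and let $S=\mathsf{Seed}(X,Y)$. Then both $X$ and $Y$ are light for $S$, except with probability $6\cdot2^{-\gamma d}$.

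*Proof.* Let $T_x$ be the set of seeds for which $x$ is not light. Lemma 2.1 gives $\Pr[U_d\in T_X]\le2\cdot2^{-2\gamma d}$. By Lemma 4.3, $\Pr[S\in T_X]\le3\cdot2^{-\gamma d}$. The same bound holds for $Y$. ∎

## 5 The Construction of Two-Source Extractors

**Construction 5.1.** The parameters are $n,m,L$ and $\varepsilon$.

*Ingredients:*

- Let $d=\lceil(m+\log(1/\varepsilon)+5)/\gamma\rceil+\lceil2c_0\log n\rceil$.
- Let $\mathsf{Seed}$ be the function from Construction 4.1 with output length $d$.
- Let $\mathsf{Ext}$ be the extractor from Corollary 2.5 with seed length $d$ and output length $L$.

*On input $(x,y)$:*

1. Compute $s=\mathsf{Seed}(x,y)$.
2. Output the $m$-bit string $\mathsf{IP}(\mathsf{Ext}(x,s),\mathsf{Ext}(y,s))$.

**Lemma 5.2.** There is a constant $C$ such that the following holds. If $0<\varepsilon\le1/2$, $3L\le n$ and $\mathsf R(L)\ge(m\log(n/\varepsilon))^C$, then Construction 5.1 is an explicit $(3L,\varepsilon)$ two-source extractor that is strong in each source.

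*Proof.* Let $\Lambda=m\log(n/\varepsilon)\ge2$. Then $d=O(\Lambda)$, $k_0=\Lambda^{O(1)}$ and $L\ge\mathsf R(L)-1\ge\Lambda^C-1$. For a large enough $C$, we therefore have:

- $n$ is large enough for Construction 4.1;
- $m\le L$ and $k_0+2d\le L$;
- $L$ is $(2^{k_0}+3,\,2^{-2d})$-hard, by Lemma 3.4.

Let $X,Y$ be independent $(n,3L)$-sources. Let $S$ be the seed and $W$ the output. Fix $w\ne0$ and functions $\phi,\psi$ with values in $[-1,1]$. For each $s$ define
$$\phi_s(x)=\phi(x)\,[x\text{ is light for }s],\qquad\psi_s(y)=\psi(y)\,[y\text{ is light for }s],$$
and let $F_s(x,y)=[\mathsf{Seed}(x,y)=s]$. By Corollary 4.4,
$$\big|\mathbb E[\phi(X)\psi(Y)\chi_w(W)]\big|\le6\cdot2^{-\gamma d}+\sum_s\Big|\mathbb E\big[\phi_s(X)\psi_s(Y)F_s(X,Y)\,\chi_w\big(\mathsf{IP}(\mathsf{Ext}(X,s),\mathsf{Ext}(Y,s))\big)\big]\Big|.$$

In each term of the sum, $s$ is a constant and the expectation is over the original independent sources. By Lemma 4.2, $F_s$ has depth at most 7 and size at most $2^{k_0}$. So Lemma 3.5 applies with $A=B=\mathsf{Ext}(\cdot,s)$, and each term is at most $16\cdot2^{-2d}$. The right hand side is thus at most
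$$6\cdot2^{-\gamma d}+16\cdot2^{-d}\le22\cdot2^{-\gamma d}\le2^{-m}\varepsilon .$$

Taking $\phi=1$ and applying Lemma 2.2 gives $(W,Y)\approx_\varepsilon(U_m,Y)$. Taking $\psi=1$ gives the same for $X$. ∎

*Proof of Theorem 1.6.* Apply Lemma 5.2 with $L=\lfloor k/3\rfloor$, error $\varepsilon/2$ and $m=\lceil c_0\log(2n/\varepsilon)\rceil$. Its hypothesis holds if the constant in the theorem is large enough. We obtain $W$ with $(W,Y)\approx_{\varepsilon/2}(U_m,Y)$.

The hypothesis of the theorem also gives $m\le0.09k$. So Theorem 2.4 provides a $(k,\varepsilon/2)$-extractor $\mathsf{Ext}^*$ with seed length $m$ and output length $\lfloor0.9k\rfloor$. The output $\mathsf{Ext}^*(Y,W)$ is $\varepsilon$-close to uniform. ∎

## 6 Non-Malleable Two-Source Extractors

For $x\in\{0,1\}^n$ and $s\in\mathbb F_{2^d}$, let $h_s(x)=\sum_{j=1}^nx_js^{j-1}$. If $x\ne x'$, then $h_s(x)=h_s(x')$ for at most $n$ values of $s$.

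**Construction 6.1.** The parameters are $n,t,m,L$ and $\varepsilon$.

*Ingredients:*

- Let $d=\lceil(m+\log(tn/\varepsilon)+6)/\gamma\rceil+\lceil2c_0\log n\rceil$ and $\eta=2^{-(3t+4)d}$.
- Let $\mathsf{Seed}$ be the function from Construction 4.1 with output length $d$.
- Let $\mathsf{AdvCB}$ be the $(t,\ell,\eta)$-correlation breaker from Theorem 2.7, with advice length $3d$, output length $L$ and seed length $\ell=(tdL)^{O(1)}$.
- Let $\mathsf{Ext}$ be the extractor from Corollary 2.5 with seed length $d$ and output length $\ell$.
- Let $\mathsf{Ext}'$ be the strong $(2L+\ell,\eta)$-extractor from Theorem 2.4 with output length $L$ and its seed lengthened to $\ell$ bits.

*On input $(x,y)$:*

1. Compute $s=\mathsf{Seed}(x,y)$ and the advice $\alpha=(s,h_s(x),h_s(y))$.
2. Compute $\sigma=\mathsf{Ext}(y,s)$ and $\tau=\mathsf{Ext}(x,s)$.
3. Compute $A=\mathsf{AdvCB}(x,\sigma,\alpha)$ and $B=\mathsf{Ext}'(y,\tau)$.
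4. Output the $m$-bit string $\mathsf{IP}(A,B)$.

*Proof of Theorem 1.7.* Let $\Lambda=tm\log(n/\varepsilon)$. The quantities $t$, $d$, $k_0$ and $\log(1/\eta)$ are all $\Lambda^{O(1)}$, while $L\ge\Lambda^C-1$. For a large enough $C$ they are all at most $L$, and $\ell=L^{O(1)}$ with an exponent that does not depend on $C$. Hence we may assume that
$$k\ge(t+3)\ell+2L+k_0+2d+\log(1/\eta).\tag{2}$$
By Lemma 3.4 we may also assume that $L$ is $\big((t+1)2^{k_0}+6,\,\eta\big)$-hard.

Let $X,Y,f_i,g_i$ and $W_0,\dots,W_t$ be as in Definition 1.3, and let $f_0,g_0$ be the identity. Write $S=\mathsf{Seed}(X,Y)$. Fix $w\ne0$ and a function $\theta$ with values in $[-1,1]$. By Lemma 2.2 it suffices to show
$$\big|\mathbb E[\chi_w(W_0)\,\theta(W_1,\dots,W_t,Y)]\big|\le2^{-m}\varepsilon.\tag{3}$$

We first discard two unlikely events.

The first is that $X$ or $Y$ is not light for $S$ with respect to $\mathsf{Ext}$. By Corollary 4.4 this has probability at most $6\cdot2^{-\gamma d}$.

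The second is that the advice of some tampered execution equals the original advice. Suppose this happens in execution $i$, and suppose $f_i$ has no fixed points. Then the two seeds are equal and $h_S(X)=h_S(f_i(X))$. For each value of $X$ this confines $S$ to a set of at most $n$ seeds. By Lemma 4.3, the probability is at most $2^{-d}+n2^{-(1-\gamma)d}$. The case where $g_i$ has no fixed points is symmetric. Summing over $i$, the second event has probability at most $2tn\cdot2^{-\gamma d}$.

We split the remaining expectation according to the advice strings. Fix a tuple $\bar\alpha=(\alpha_0,\dots,\alpha_t)$ with $\alpha_0\notin\{\alpha_1,\dots,\alpha_t\}$, and let $s_i$ be the seed recorded in $\alpha_i$. Let $F(x,y)$ indicate that the $t+1$ executions produce exactly these advice strings.

The predicate $F$ is the AND of the predicates $\mathsf{Seed}(f_i(x),g_i(y))=s_i$, one condition on $x$, and one condition on $y$. So it is a rectangle circuit of depth at most 8 and size at most $(t+1)2^{k_0}+3$. From now on, *light* means light for $s_0$.

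**Claim 6.2.** For every such tuple $\bar\alpha$,
$$\Big|\mathbb E\big[[X\text{ is light}]\,[Y\text{ is light}]\,F(X,Y)\,\chi_w(W_0)\,\theta(W_1,\dots,W_t,Y)\big]\Big|\le32\eta .$$

*Proof of the claim.* Using the constants $s_i$ and $\alpha_i$, define the following random variables on the whole probability space, for $0\le i\le t$:
$$\sigma_i=\mathsf{Ext}(g_i(Y),s_i),\qquad\tau_i=\mathsf{Ext}(f_i(X),s_i),$$
$$A_i=\mathsf{AdvCB}(f_i(X),\sigma_i,\alpha_i),\qquad B_i=\mathsf{Ext}'(g_i(Y),\tau_i).$$
Whenever $F(X,Y)=1$ we have $W_i=\mathsf{IP}(A_i,B_i)$. So we may replace each $W_i$ by $\mathsf{IP}(A_i,B_i)$ in the claim. We never condition on $F$.

The tuple $\bar\sigma=(\sigma_0,\dots,\sigma_t)$ is a function of $Y$, and $\bar\tau=(\tau_0,\dots,\tau_t)$ is a function of $X$. By the definition of lightness, for every string $z\in\{0,1\}^\ell$,
$$\Pr[Y\text{ is light},\ \sigma_0=z]\le2^{1-\ell},\qquad\Pr[X\text{ is light},\ \tau_0=z]\le2^{1-\ell}.\tag{4}$$

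Let $\Pi=(\bar\sigma,\bar\tau,A_1,\dots,A_t)$. Each event $\Pi=\pi$ is a rectangle. Its condition on $Y$ fixes $\bar\sigma$. Its condition on $X$ fixes $\bar\tau$ and, for these values of $\sigma_i$, fixes $A_1,\dots,A_t$. Conditioned on $\Pi=\pi$, we therefore have:

- $X$ and $Y$ are independent;
- $A_0$ is a function of $X$, and $B_0$ is a function of $Y$;
- $\mathsf{IP}(A_i,B_i)$ is a function of $Y$ for every $i\ge1$.

Call an outcome *$A$-heavy* if its value of $A_0$ has probability more than $2^{1-L}$ conditioned on its value of $\Pi$. Define *$B$-heavy* in the same way. We show that both are unlikely for light inputs.

For a fixed value of $\bar\sigma$, consider the following distance, over the randomness of $X$:
$$\delta(\bar\sigma)=\Delta\big((A_0,A_1,\dots,A_t,\bar\tau),(U_L,A_1,\dots,A_t,\bar\tau)\big).$$
It is defined for every tuple of $\ell$-bit strings. Let $\delta^*(z)$ be its maximum over the tuples with $\sigma_0=z$.

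By (2) and Lemma 2.3, $X$ retains entropy $\ell$ after $\bar\tau$ is fixed, except with probability $\eta$. For each such fixing, apply Definition 2.6 with a uniform seed $z$, taking the tampered seeds to be the maximizers for $z$. This gives $\mathbb E_z[\delta^*(z)]\le2\eta$. By Lemma 2.1, (4) and the independence of $X$ and $Y$,
$$\Pr[Y\text{ is light and the outcome is }A\text{-heavy}]\le\sum_z2^{1-\ell}\cdot2\delta^*(z)\le8\eta .$$

Next, the distribution of $Y$ given $\Pi$ equals its distribution given $\bar\sigma$. So whether an outcome is $B$-heavy is determined by $(Y,\tau_0)$. By (2) and Lemma 2.3, for a uniform seed $Z$ independent of $Y$,
$$(\mathsf{Ext}'(Y,Z),Z,\bar\sigma)\approx_{2\eta}(U_L,Z,\bar\sigma).$$
By Lemma 2.1, the pair $(Y,Z)$ satisfies the condition for being $B$-heavy with probability at most $4\eta$. By (4) and independence,
$$\Pr[X\text{ is light and the outcome is }B\text{-heavy}]\le8\eta .$$

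Thus the heavy outcomes contribute at most $16\eta$ to the expectation in the claim.

For the other outcomes, condition on $\Pi=\pi$ and apply Lemma 3.5 to the conditioned sources, the circuit $F$, and the maps $A_0$ and $B_0$. We use
$$\phi=[X\text{ is light}]\,[\text{not }A\text{-heavy}],$$
$$\psi=[Y\text{ is light}]\,[\text{not }B\text{-heavy}]\;\theta\big(\mathsf{IP}(A_1,B_1),\dots,\mathsf{IP}(A_t,B_t),Y\big).$$
Given $\Pi=\pi$, the first is a function of $X$ and the second is a function of $Y$. They vanish where Lemma 3.5 requires. So the conditional expectation is at most $16\eta$ in absolute value. Averaging over $\pi$ proves the claim. ∎

There are at most $2^{3d(t+1)}$ tuples $\bar\alpha$, so together they contribute at most $32\cdot2^{-d}$. Adding the two discarded events, the left hand side of (3) is at most
$$6\cdot2^{-\gamma d}+2tn\cdot2^{-\gamma d}+32\cdot2^{-d}\le40tn\cdot2^{-\gamma d}\le2^{-m}\varepsilon .$$
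Every ingredient runs in time $\mathrm{poly}(n)$, so the construction is explicit. ∎

We now derive the last two theorems. Let $C\ge2$ be a constant for which both Theorem 1.6 and Theorem 1.7 hold.

*Proof of Theorem 1.8.* The two families are the constructions above, run with the stated parameters. For the second family we take $L=\lfloor k^{1/C}\rfloor$. At lengths where the parameters are out of range, the functions output zeros.

Let $a=3bC/\delta+1$. By Theorem 1.5 there are infinitely many $L_0$ with $\mathsf R(L_0)\ge(\log L_0)^a$. For such an $L_0$, let $n$ be the least integer with $2^{(\log n)^\delta}\ge L_0^C$. Then $\log n\le(C\log L_0)^{1/\delta}+1$. So when $L_0$ is large,
$$(tm\log(n/\varepsilon))^C\le(\log L_0)^a\le\mathsf R(L_0).$$

Both $\lfloor k/3\rfloor$ and $\lfloor k^{1/C}\rfloor$ are at least $L_0$, and $\mathsf R$ is non-decreasing. Hence Theorems 1.6 and 1.7 apply at this length. These lengths $n$ tend to infinity with $L_0$. ∎

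*Proof of Theorem 1.9.* For the first item, let $\varepsilon=2^{-k^{1/C'}}$. Then $\log(n/\varepsilon)\le2k^{1/C'}$. If $C'>2C/\beta$ and $n$ is large, then
$$(\log(n/\varepsilon))^C\le\lfloor k/3\rfloor^\beta\le\mathsf R(\lfloor k/3\rfloor),$$
so Theorem 1.6 applies.

For the second item, apply Theorem 1.7 with $L=\lceil(tm\log(n/\varepsilon))^{C/\beta}\rceil$. The condition $L^C\le k$ holds when $C'$ is large enough. ∎

## 7 Discussion and Open Problems

The constructions use $\mathsf R$ only through the correlation bound in Definition 3.3. So the conclusions of Theorem 1.9 would also follow from a direct proof that every large $L$ is $(2^{L^{\Omega(1)}},2^{-L^{\Omega(1)}})$-hard. It would be interesting to find an elementary proof of this for the particular circuits in Section 4.

The exponents in our reduction are large. They come from the correlation breaker, from Theorem 2.9 and from the probabilistic polynomials. This analysis therefore does not reach the optimal entropy $O(\log(n/\varepsilon))$. Reaching it is open even for $\varepsilon=1/n$.

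Finally, the argument does not need the seed to be uniform or independent of the sources. It needs the seed to have high entropy, and to be computed in a class against which correlation bounds are available. Sumset sources are a natural next setting for this approach.

## References

[AGM03] N. Alon, O. Goldreich, Y. Mansour. Almost $k$-wise independence versus $k$-wise independence. *Information Processing Letters*, 2003.

[BCDLT18] A. Ben-Aroya, E. Chattopadhyay, D. Doron, X. Li, A. Ta-Shma. A new approach for constructing low-error, two-source extractors. *CCC*, 2018.

[BCDT19] A. Ben-Aroya, G. Cohen, D. Doron, A. Ta-Shma. Two-source condensers with low error and small entropy gap via entropy-resilient functions. *RANDOM*, 2019.

[BDT17] A. Ben-Aroya, D. Doron, A. Ta-Shma. An efficient reduction from two-source to non-malleable extractors: achieving near-logarithmic min-entropy. *STOC*, 2017.

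[BFS86] L. Babai, P. Frankl, J. Simon. Complexity classes in communication complexity theory. *FOCS*, 1986.

[Bou05] J. Bourgain. More on the sum-product phenomenon in prime fields and its applications. *International Journal of Number Theory*, 2005.

[Bra10] M. Braverman. Polylogarithmic independence fools $\mathsf{AC}^0$ circuits. *Journal of the ACM*, 2010.

[BRS91] R. Beigel, N. Reingold, D. Spielman. The perceptron strikes back. *Structure in Complexity Theory*, 1991.

[CG88] B. Chor, O. Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. *SIAM Journal on Computing*, 1988.

[CG14] M. Cheraghchi, V. Guruswami. Non-malleable coding against bit-wise and split-state tampering. *TCC*, 2014.

[CGL16] E. Chattopadhyay, V. Goyal, X. Li. Non-malleable extractors and codes, with their many tampered extensions. *STOC*, 2016.

[CL16] E. Chattopadhyay, X. Li. Explicit non-malleable extractors, multi-source extractors, and almost optimal privacy amplification protocols. *FOCS*, 2016.

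[Coh16] G. Cohen. Non-malleable extractors: new tools and improved constructions. *CCC*, 2016.

[CZ19] E. Chattopadhyay, D. Zuckerman. Explicit two-source extractors and resilient functions. *Annals of Mathematics*, 2019.

[DEOR04] Y. Dodis, A. Elbaz, R. Oliveira, R. Raz. Improved randomness extraction from two independent sources. *RANDOM*, 2004.

[DG26] D. Doron, J. Goodman. Low-error extractors. arXiv:2612.49346.

[GRS06] A. Gabizon, R. Raz, R. Shaltiel. Deterministic extractors for bit-fixing sources by obtaining an independent seed. *SIAM Journal on Computing*, 2006.

[GUV09] V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *Journal of the ACM*, 2009.

[IP26] *Inner product is hard for randomized PP protocols*. Preprint, arXiv:2612.35214.

[KKL88] J. Kahn, G. Kalai, N. Linial. The influence of variables on Boolean functions. *FOCS*, 1988.

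[Lew26] M. Lewko. The Vinogradov system in finite fields and two-source extractors with arbitrarily small min-entropy rate. arXiv:2611.34837.

[Li19] X. Li. Non-malleable extractors and non-malleable codes: partially optimal constructions. *CCC*, 2019.

[Li23] X. Li. Two source extractors for asymptotically optimal entropy, and (many) more. *FOCS*, 2023.

[Li26] X. Li. Asymptotically optimal two source extractors for arbitrary constant entropy rate. arXiv:2611.32086.

[LZ24] X. Li, Y. Zhong. Two-source and affine non-malleable extractors for small entropy. *ICALP*, 2024.

[MW97] U. Maurer, S. Wolf. Privacy amplification secure against active adversaries. *CRYPTO*, 1997.

[Sha08] R. Shaltiel. How to get more mileage from randomness extractors. *Random Structures & Algorithms*, 2008.

[Tar93] J. Tarui. Probabilistic polynomials, $\mathsf{AC}^0$ functions and the polynomial-time hierarchy. *Theoretical Computer Science*, 1993.

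[Wun12] H. Wunderlich. A note on a problem in communication complexity. Preprint, 2012.
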